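\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem*{defn*}{Definition}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}

\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\uu}{\mathbf u}

\title{Fields of characteristic zero with few $1$-types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a field of characteristic zero whose Cantor rank is an ordinal, finite or infinite, is algebraically closed. In particular, this holds for a countable field of characteristic zero with countably many $1$-types over itself. More generally, a weakly small field of characteristic zero is algebraically closed as soon as it has a minimal definable subset, or fails to eliminate $\exists^\infty$, or is $n$-dependent for some $n$. The proof combines an ergodic theorem for polynomials with a growth argument in finitely generated fields.
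\end{abstract}

\maketitle

Wagner proved in \cite{W1} that an infinite field with a small theory is algebraically closed. He asked whether it is enough that the field be \emph{weakly small}, that is, have countably many $1$-types over each of its finite subsets. Milliet \cite{Mil} gave a positive answer in characteristic $2$, and showed that in characteristic $p$ there is no finite extension of degree divisible by $p$. The difficulty is that Macintyre's argument \cite{Mac} takes place in a finite extension of the field, hence in a Cartesian power, about which the hypothesis says nothing. This paper deals with characteristic zero. The results involve two notions.

\begin{defn*}
A structure $M$ has \emph{ordinal Cantor rank} if every point of $S_1(M)$ has an ordinal Cantor--Bendixson rank. A family of sets \emph{shatters} a set $A$ if every subset of $A$ is the trace on $A$ of a member of the family. A formula $\varphi(x,\theta)$ shatters $A$ if the family of its instances does.
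\end{defn*}

Cantor rank (see \cite{Poi2}) is computed like Morley rank, but in $M$ itself rather than in a saturated extension, and it does not imply stability. The structures of Cantor rank $1$ and degree $1$ are the minimal ones. Podewski \cite{Pod} conjectured that a minimal field is algebraically closed. In positive characteristic, this was proved by Wagner \cite{W2} and extended to $d$-minimal fields by Poizat \cite{Poi}. In characteristic zero, Krupi\'nski, Tanovi\'c and Wagner \cite{KTW} reduced it to fields carrying a definable partial order with an infinite chain. Koenigsmann proved it for large fields, and Conant, Freitag, Terry and Ye for bounded ones (for both, see \cite[Section 5]{CFTY}). Podewski's conjecture in characteristic zero is the first case of the following statement, in which the rank is arbitrary.

\begin{thmA}
A field of characteristic zero with ordinal Cantor rank is algebraically closed.
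\end{thmA}

We derive it from a theorem on all weakly small fields.

\begin{thmB}
Let $K$ be a weakly small field of characteristic zero, possibly with extra structure. If $K$ is not algebraically closed, then
\begin{enumerate}
\item a single existential formula of the language of rings shatters every finite subset of $K$;
\item $K$ eliminates $\exists^\infty$;
\item every infinite definable subset of $K$ splits into two infinite definable parts.
\end{enumerate}
\end{thmB}

This falls short of a full answer to Wagner's question in characteristic zero: we do not know whether a weakly small field can have all three properties.

Section~\ref{tools} gathers the tools. Section~\ref{tame} concerns families of subsets of a finitely generated field which are invariant under homographies and fail to shatter one finite set. We show that a member which contains a large enough finite set contains an affine copy of every finite set. When there are few types, this yields a uniform zero-one law for densities. In Section~\ref{WSF}, that law replaces the missing rank on $K^n$ and gives the first point of Theorem~B. In Section~\ref{finite}, we obtain the other two points by counting finite sets, and deduce Theorem~A.

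\section{Weakly small and ergodic tools}\label{tools}

All fields are commutative and of characteristic zero. They may carry extra structure, and definable means definable with parameters. For an $A$-definable set $X$, we write $CB_A(X)$ for the Cantor--Bendixson rank of the space of types over $A$ concentrating on $X$. The empty set has rank $-1$. When the rank is an ordinal, it is attained by finitely many types, whose number is the \emph{degree} of $X$. This is the case if $K$ is weakly small, $A$ is finite and $X$ is a non-empty subset of $K$. Rank and degree are preserved by $A$-definable bijections. A definable subring of a weakly small field is weakly small.

\begin{fact}[{\cite[Lemma 1.3]{Mil}}]\label{fibres}
If there is an $A$-definable map from $X$ onto $Y$ with fibres of bounded finite size, then $CB_A(X)=CB_A(Y)$.
\end{fact}

\begin{fact}[{\cite{W1}, \cite[Corollaries 2.5 and 5.4]{Mil}}]\label{cyclic}
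A weakly small field of characteristic zero has no proper cyclic extension. A weakly small integral domain is a field.
\end{fact}

\begin{lem}\label{rac}
A definable subfield $F$ of a weakly small field $K$ is relatively algebraically closed in $K$.
\end{lem}

\begin{proof}
Suppose that $L=F(\alpha)\subset K$ has finite degree $m>1$ over $F$. We work over a finite set containing $\alpha$ and defining the finitely many fields between $F$ and $L$. By Fact~\ref{cyclic}, none of these fields has a proper cyclic extension, so $L/F$ has no non-trivial automorphism. Distinct generators of $L/F$ thus have distinct minimal polynomials. Identify $F^m$ with the set of monic polynomials of degree $m$. The set $X$ of generators is then in definable bijection with a set $I\subset F^m$ of irreducible polynomials.

An intermediate field $M\neq L$ has infinitely many disjoint translates $M+n\alpha$, for $n\in\Z$, so its rank is smaller than that of $L$. Therefore $I$, $X$, $L$ and $F^m$ all have the same rank and degree, and $F^m\setminus I$ has smaller rank. But $F^m\setminus I$ contains the set of split polynomials, which is the image of $F^m$ under a map with fibres of size at most $m!$. This contradicts Fact~\ref{fibres}.
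\end{proof}

\begin{lem}\label{translate}
Let $K$ be weakly small, $A\subset K$ finite, and $F$ an $A$-definable subfield. Let $k$ be a subfield of $F\cap dcl(A)$, and $\Phi$ a non-empty finite subset of $k$. If an $A$-definable set $Y\subset F$ contains no translate $u+\Phi$ with $u\in F$, then $CB_A(Y)<CB_A(F)$.
\end{lem}

\begin{proof}
The additive group of $k$ permutes the finitely many types of maximal rank in $F$. Being divisible, it fixes each of them. If one of them contained $Y$, it would contain $\bigcap_{v\in\Phi}(Y-v)$, which is empty.
\end{proof}

A \emph{F\o lner sequence} in a countable field $k$ is a sequence of non-empty finite sets $\Phi_N$ such that $|(\Phi_N+u)\mathbin\triangle\Phi_N|/|\Phi_N|$ tends to $0$ for every $u\in k$. Such sequences exist, and $|\Phi_N|$ tends to infinity. The next result is the analogue for fields of a theorem of Frantzikinakis and Kra \cite{FK}.

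\begin{fact}[Best, Ferr\'e Moragues \cite{BF}]\label{ergodic}
Let $k$ be a countable field of characteristic zero, $(\Phi_N)$ a F\o lner sequence, and $(\tau_u)_{u\in k}$ an ergodic measure preserving action of $(k,+)$ on a probability space $(\Omega,\mu)$. Let $P_1,\dots,P_n$ be polynomials in one variable over $k$, no non-trivial $k$-linear combination of which is constant. For all $f_1,\dots,f_n\in L^\infty(\mu)$,
$$\frac1{|\Phi_N|}\sum_{c\in\Phi_N}\ \prod_{i=1}^n f_i\circ\tau_{P_i(c)}\longrightarrow\prod_{i=1}^n\int f_i\,d\mu\qquad\text{in }L^2(\mu).$$
\end{fact}

\section{Tame families}\label{tame}

In this section, $k$ is a finitely generated field and $(\Phi_N)$ is a F\o lner sequence in $k$. An \emph{affine map} is a map $x\mapsto y+tx$ with $y\in k$ and $t\in k^\times$. The \emph{density} of a set $X$ in a finite set $\Phi$ is $|X\cap\Phi|/|\Phi|$.

\begin{defn}
An \emph{invariant family} is a family of subsets of $k\cup\{\infty\}$ which is stable under $\mathrm{PGL}_2(k)$. It is \emph{tame} if it fails to shatter some finite subset of $k$. A set is \emph{thick} if it contains an affine image of every finite subset of $k$.
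\end{defn}

Let $\partial X$ be the set of $u\in k$ such that exactly one of $u$ and $u+1$ lies in $X$.

\begin{lem}\label{edges}
An invariant family $\G$ is tame if and only if the density of $\partial X$ in $\Phi_N$ tends to $0$, uniformly for $X\in\G$.
\end{lem}

\begin{proof}
As the characteristic is zero, there is a set $X\subset k$ with $\partial X=k$. So if $\G$ shatters $\Phi_N\cup(\Phi_N+1)$, then $\partial X\supset\Phi_N$ for some $X\in\G$. This proves that the condition is sufficient.

Conversely, suppose that for some $\varepsilon>0$ and infinitely many $N$ there is $X_N\in\G$ with $\partial X_N$ of density at least $\varepsilon$ in $\Phi_N$. We use Furstenberg's correspondence principle \cite{Fur}. Let $\Omega$ be the closure in $\{0,1\}^k$ of the set of indicator functions $1_X$, for $X\in\G$. The group $(k,+)$ acts on $\Omega$ by $(\tau_u\omega)(x)=\omega(x+u)$. Average the point masses at $\tau_u1_{X_N}$ over $u\in\Phi_N$, and take a weak limit along a subsequence. We get an invariant probability measure giving positive mass to the clopen set $\{\omega(0)\neq\omega(1)\}$. By the Krein--Milman theorem, some ergodic invariant probability measure $\mu$ has the same property. Then $\delta=\mu\{\omega(0)=1\}$ is neither $0$ nor $1$.

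Let $A\subset k$ be finite and $S\subset A$. For $a\in A$, put
$$P_a(c)=c\prod_{a'\in A\setminus\{a\}}(c-a').$$
These polynomials are linearly independent and vanish at $0$, so Fact~\ref{ergodic} applies to them. Let $\Omega_c$ be the clopen set of all $\omega$ with $\{a\in A:\omega(P_a(c))=1\}=S$. The average of $\mu(\Omega_c)$ over $c\in\Phi_N$ tends to $\delta^{|S|}(1-\delta)^{|A\setminus S|}>0$. Hence $\Omega_c$ is non-empty for some $c\notin A\cup\{0\}$, and it contains $1_X$ for some $X\in\G$. Put $t=c\prod_{a\in A}(c-a)$. The homography $x\mapsto t/(c-x)$ sends $a$ to $P_a(c)$, so the preimage of $X$ under it has trace $S$ on $A$. Thus $\G$ is not tame.
\end{proof}

\begin{cor}\label{boole}
A finite union of tame families is tame. If $\G$ is tame, then for every $r$, so is the family of Boolean combinations of $r$ members of $\G$.
\end{cor}

\begin{proof}
If $X$ is a Boolean combination of $X_1,\dots,X_r$, then $\partial X\subset\bigcup_i\partial X_i$. Both statements now follow from Lemma~\ref{edges}.
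\end{proof}

Our random variables take finitely many values. For two of them, $\dist(w,w')$ is the supremum of $|\Prob(w\in E)-\Prob(w'\in E)|$ over all sets $E$. Applying the same map to $w$ and $w'$ does not increase it.

\begin{lem}\label{period}
Let $\G$ be tame and $\varepsilon>0$. There is a finite set $\Phi\subset k$ with the following property. Let $t\in k$, and let $w$ be a random element of $k$ such that $\dist(w,w+tv)\leq\varepsilon$ for all $v\in\Phi$. Then for all $X\in\G$,
$$\Prob(w\in X\text{ and }w+t\notin X)\leq2\varepsilon.$$
\end{lem}

\begin{proof}
Choose $\Phi$ in which $\partial X$ has density at most $\varepsilon$ for every $X\in\G$. We may assume $t\neq0$. For each value of $w$, the set $(X-w)/t$ belongs to $\G$. So the average over $v\in\Phi$ of $\Prob(w+tv\in X\text{ and }w+tv+t\notin X)$ is at most $\varepsilon$. Each term of this average is within $\varepsilon$ of the probability to be bounded.
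\end{proof}

\begin{lem}\label{copy}
Let $\G$ be tame, $B\subset k$ finite and $\delta>0$. There are a finite set $E\subset k$ and $\varepsilon>0$ with the following property. If $\dist(w,w+u)\leq\varepsilon$ for all $u\in E$, then every $X\in\G$ with $\Prob(w\in X)\geq\delta$ contains a translate of $B$.
\end{lem}

\begin{proof}
Take $2\varepsilon|B|<\delta$, let $\Phi$ be given by Lemma~\ref{period}, and put $E=B\cdot\Phi$. Then $w+B\subset X$ with probability at least $\delta-2\varepsilon|B|>0$.
\end{proof}

The next proposition is the main step. Its use of the elements $1/(c-a)$ is reminiscent of the way Johnson recognises finite intersections of valuation rings \cite{Joh}.

\begin{prop}\label{growth}
For every tame family $\G$, there is a finite set $B\subset k$ such that every member of $\G$ containing $B$ is thick.
\end{prop}

\begin{proof}
Let $A\subset k$ be a finite set, and $S\subset A$ a subset which is not the trace of a member of $\G$. If $S=A$, then $B=A$ will do, so assume $S\neq A$. Put $n=|A|$ and $\eta=1/(4n)$. For every $X\in\G$ and every homography $\gamma$,
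\begin{equation}\label{rule}
\text{if }\gamma(S)\subset X,\text{ then }\gamma(z)\in X\text{ for some }z\in A\setminus S.
\end{equation}

Choose generators $\xi_1,\dots,\xi_r$ of the field $k$ such that $A\subset\Z[\xi_1,\dots,\xi_r]$. After adding integers to them, none is zero or a root of unity. Let $\Lambda=\Z[T_1,\dots,T_r]$, and put $T_0=2$. We map $\Lambda$ to $k$ by $T_i\mapsto\xi_i$. An element of $\Lambda$ stands for its image whenever we divide by it or ask whether it lies in a subset of $k$. We also fix a lift in $\Lambda$ of each element of $A$.

For $D=(D_0,\dots,D_r)\in\N^{r+1}$, let $\Bx(D)$ be the set of polynomials in $\Lambda$ having degree at most $D_i$ in $T_i$ for $i\geq1$, and coefficients of absolute value at most $2^{D_0}$. Let $\uu_0,\dots,\uu_r$ be the unit vectors. For an integer $m$, we write $D+m$ for $D+(m,\dots,m)$. Say that $X$ is \emph{$D$-full} if a uniformly chosen element of $\Bx(D)$ lies in some fixed affine image of $X$ with probability at least $1-\eta$.

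Let $N$ be a large integer, $e=\lfloor N^{1/2}\rfloor$ and $\ell=\lfloor N^{1/4}\rfloor$. We shall prove that for all $X\in\G$, all $D$ with entries in $[N/2,2N]$ and all $0\leq i\leq r$,
\begin{equation}\label{step}
\text{if $X$ is $D$-full, then it is $(D+e\uu_i-5\ell)$-full.}
\end{equation}
The symbols $O$ and $o$ refer to $N\to\infty$, and are uniform in $X$, $D$ and $i$. Put $c=T_i^e$. Its image lies outside $A$ when $N$ is large. We shall use two estimates.
\begin{itemize}
\item[(a)] One has $\Bx(E)\pm\Bx(E)\subset\Bx(E+1)$. If $H$ is a polynomial over $\Lambda$ of degree at most $n$ which does not depend on $N$, then $H(c)\Bx(E)\subset\Bx(E+ne\uu_i+O(1))$.
\item[(b)] If the entries of $E$ lie in $[\ell,2N]$, if $y$ is uniform in $\Bx(E)$ and $x\in\Bx(E-\ell)$, then $\dist(y,y+x)\leq(2N+1)^r2^{-\ell}=o(1)$.
\end{itemize}
The first is clear. For the second, each of the at most $(2N+1)^r$ independent coefficients of $y$ contributes at most $2^{-\ell}$.

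\textit{(1) We first find positive density in a larger set.}

Replacing $X$ by an affine image, assume $\Prob(y\in X)\geq1-\eta$, where $y$ is uniform in $\Bx(D)$. Put $D'=D-ne\uu_i-2\ell$, and let $s$ be uniform in $\Bx(D')$ and independent of $y$. Put
$$Q=\prod_{a\in S}(c-a)\qquad\text{and}\qquad\gamma(x)=y+\frac{sQ}{c-x}.$$
When the other coefficients of $s$ are fixed, at most one value of its constant coefficient makes its image vanish. So $\gamma$ is a homography with probability $1-o(1)$. For $a\in S$, the polynomial $s\prod_{a'\in S\setminus\{a\}}(c-a')$ lies in $\Bx(D-\ell)$ by (a), so $\Prob(\gamma(a)\notin X)\leq\eta+o(1)$ by (b). Hence, with probability at least $1/2$, the map $\gamma$ is a homography sending $S$ into $X$. By \eqref{rule}, there is $z\in A\setminus S$ with $\Prob(\gamma(z)\in X)\geq1/(2n)$. Setting
$$w=(c-z)y+Qs\qquad\text{and}\qquad X'=(c-z)X,$$
we have $\Prob(w\in X')\geq1/(2n)$.

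\textit{(2) Next, $w$ is almost invariant under a dilate of a longer box.}

Let $\rho=\prod_{a\in S}(z-a)$, whose image is not zero. There are polynomials $G$ and $H$ over $\Lambda$, of degree at most $n$ and depending only on $S$ and $z$, such that
$$c^{n+1}=z^{n+1}+(c-z)G(c)\qquad\text{and}\qquad Q=\rho+(c-z)H(c).$$
Let $x\in\Bx(D+e\uu_i-4\ell)$. Write $x=c^{n+1}x_1+x_0$, by Euclidean division in $T_i$ if $i\geq1$, and by dividing each coefficient and rounding towards zero if $i=0$. Since $(n+1)e\leq D_i-ne-4\ell$ for large $N$, both $x_1$ and $x_0$ lie in $\Bx(D'-2\ell)$. Put
$$v=z^{n+1}x_1+x_0\qquad\text{and}\qquad u=\rho\,G(c)x_1-H(c)v.$$
By (a), we have $v\in\Bx(D'-\ell)$ and $u\in\Bx(D-\ell)$. Moreover $x=(c-z)G(c)x_1+v$, whence
$$\rho x=(c-z)u+Qv.$$
So $w+\rho x=(c-z)(y+u)+Q(s+v)$. By (b), $\dist(w,w+\rho x)=o(1)$, uniformly in $x$.

\textit{(3) We now raise the density back to $1-\eta$.}

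Let $\Phi$ be given by Lemma~\ref{period} for $\varepsilon=\eta/(4n)$. Choose $q\in\Lambda$ with non-zero image such that $q\Phi$ is the image of a finite set $\Psi\subset\Lambda$. These do not depend on $N$. If $x\in\Bx(D+e\uu_i-5\ell)$, then $x\Psi\subset\Bx(D+e\uu_i-4\ell)$. By the second step, Lemma~\ref{period} applies to $w$ and $t=\rho qx$, and gives
$$\Prob(w\in X'\text{ and }w+\rho qx\notin X')\leq\frac{\eta}{2n}\leq\eta\,\Prob(w\in X').$$
Average this over $x\in\Bx(D+e\uu_i-5\ell)$. For some value $w_0$ of $w$, the proportion of $x$ with $w_0+\rho qx\notin X'$ is at most $\eta$. As $(X'-w_0)/(\rho q)$ is an affine image of $X$, this proves \eqref{step}.

\textit{(4) Conclusion.}

Apply \eqref{step} for $i=0,\dots,r$ in turn. There is $N_0$ such that for every $N\geq N_0$, an $(N,\dots,N)$-full member of $\G$ is $(N',\dots,N')$-full, where $N'=N+e-5(r+1)\ell>N$. Let $B$ be the image of $\Bx(N_0,\dots,N_0)$. A member $X$ containing $B$ is $(N,\dots,N)$-full for arbitrarily large $N$.

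Given a finite set $B'\subset k$, take $E$ and $\varepsilon$ from Lemma~\ref{copy} for $B'$ and $\delta=1/2$. Choose $\lambda\in k^\times$ such that $\lambda E$ lies in the image of $\Lambda$. If $N$ is large and $y$ is uniform in $\Bx(N,\dots,N)$, then $y/\lambda$ satisfies the hypothesis of that lemma, by (b). So an affine image of $X$ contains a translate of $B'$.
\end{proof}

Here is a first consequence, in which nothing is assumed about types.

\begin{cor}
Suppose that a field $K$ has a definable family of finite subsets such that every finite subset of $K$ lies in one of them. Then $\N$ is definable in $K$.
\end{cor}

\begin{proof}
Let $k\subset K$ be finitely generated. The traces of these sets on $k$ generate an invariant family with no thick member. By Proposition~\ref{growth}, it is not tame. So every finite subset of $K$ is the intersection of one of the given sets with a homographic image of another. Now $x\in\N$ if and only if some such intersection contains $0$, and contains $u+1$ whenever it contains $u\neq x$.
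\end{proof}

With few types, we get a zero-one law.

\begin{prop}\label{zeroone}
Let $k$ be a subfield of a weakly small field $K$. Let $\F$ be a family of definable subsets of $K$ whose traces on $k$ belong to a tame family $\G$. Then the density of $F$ in $\Phi_N$ tends to $1$ if $F\cap k$ is thick, and to $0$ otherwise, uniformly for $F\in\F$.
\end{prop}

\begin{proof}
The point $\infty$ plays no part here, and we identify members of $\G$ with their traces on $k$. By Corollary~\ref{boole}, we may assume that $\G$ is closed under complements. A member which is not thick contains no translate of the set given by Proposition~\ref{growth}. By Lemma~\ref{copy}, the densities of such members in $\Phi_N$ tend to $0$ uniformly. It remains to show that for $F\in\F$, the set $X=F\cap k$ and its complement cannot both be thick.

Suppose they are. Let $\mathcal B$ be the Boolean algebra generated by the affine images of $X$. Its elements are traces of sets definable over one finite set, so it has countably many ultrafilters. Each non-empty element thus has an ordinal rank and a degree in the Stone space of $\mathcal B$, and affine maps preserve both. Among the thick elements of $\mathcal B$, choose $Z$ of least rank, and then of least degree. Write $U\approx V$ if $U\mathbin\triangle V$ has smaller rank than $Z$. If $g$ is affine, every thick $U\in\mathcal B$ contained in $gZ$ satisfies $U\approx gZ$.

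As $g$ and $h$ range over the affine maps, the sets $gZ\cap hZ$, $gZ\cap hX$ and $gZ\setminus hX$ stay in one tame family, by Corollary~\ref{boole}. Let $B$ be given by Proposition~\ref{growth} for that family. Replacing $Z$ by an affine image, assume $B\subset Z$. If $B\subset gZ$, then $Z\cap gZ$ is thick, so $gZ\approx Z$.

Let $h$ be any affine map. As $Z$ is thick, there is $g$ with $B\cup h^{-1}B\subset gZ$. Then $gZ\approx Z$ and $hgZ\approx Z$, so that
$$hZ\approx hgZ\approx Z.$$
Now let $Y$ be either $X$ or $k\setminus X$, and choose $h$ with $B\subset hY$. The set $Z\cap hY$ is thick, so $Z\approx Z\cap hY$. Applying $h^{-1}$ and using $h^{-1}Z\approx Z$, we get $Z\approx Z\cap Y$. Both $Z\cap X$ and $Z\setminus X$ therefore have smaller rank than $Z$, which is absurd.
\end{proof}

\section{Weakly small fields}\label{WSF}

It is a classical remark that a polynomial with generic coefficients has a root, provided that genericity has the exchange property; see for instance \cite{PT,KTW}. We carry out the exchange one coordinate at a time, and measure each set by its density in a single finite grid.

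\begin{thm}\label{shatter}
Let $K$ be a weakly small field which is not algebraically closed. There is an existential formula $\varphi(x,\theta)$ of the language of rings which shatters every finite subset of $K$.
\end{thm}

\begin{proof}
Let $K(\alpha)$ be an extension of degree $d>1$, and let $k_0$ be the field generated by the coefficients of the minimal polynomial of $\alpha$. Write
$$Z^d+g_1(x)Z^{d-1}+\dots+g_d(x)$$
for the characteristic polynomial of $x_1+x_2\alpha+\dots+x_d\alpha^{d-1}$ over $K$. The $g_j$ are polynomials over $k_0$. Up to sign, they are the elementary symmetric functions of $d$ independent linear forms, so they are algebraically independent. By Steinitz exchange, we may renumber the variables so that for each $0\leq j\leq d$, the map
$$G_j=(g_1,\dots,g_j,x_{j+1},\dots,x_d)$$
has algebraically independent coordinates. Let $h$ be the product of the Jacobian determinants of the $G_j$ and of the discriminant of the characteristic polynomial. It is a non-zero polynomial over $k_0$. Put
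$$U=\{x\in K^d:h(x)\neq0\}\qquad\text{and}\qquad W_j=G_j(U).$$
On the locus $h\neq0$ over the algebraic closure of $K$, each $G_j$ has fibres of bounded finite size. In particular, every $x\in U$ is algebraic over $k_0(G_j(x))$. A squarefree characteristic polynomial is irreducible, so the points of $W_d$ are the coefficient tuples of polynomials with no root in $K$.

Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis of $K^d$. For $1\leq i\leq d$ and $0\leq j\leq d$, let $\varphi_{ij}(x;w,a_1,\dots,a_4)$ be the existential formula
$$\exists u\ \big((a_3x+a_4)u=a_1x+a_2\ \wedge\ w+u\mathbf e_i\in W_j\big).$$
Its parameters from $k_0$ can be absorbed in $\theta$. Suppose, for a contradiction, that each $\varphi_{ij}$ fails to shatter some finite set. Let $k$ be generated over $k_0$ by these finitely many finite sets, and let $A$ be a finite set of generators of $k$.

\textit{(1) We define large sets.}

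Let $\F$ be the family of all sets
$$\{u\in K:w+tu\,\mathbf e_i\in W_j\},$$
where $w\in K^d$, $t\in K^\times$, and $i,j$ are as above. It is stable under translations and dilations by elements of $K$. For each pair $i,j$, the traces of these sets on $k$ generate an invariant family whose members meet $k$ in traces of instances of $\varphi_{ij}$. These families are tame, and so is their union, by Corollary~\ref{boole}.

Fix $\varepsilon<1/(d+2)$ positive. By Proposition~\ref{zeroone}, there is a finite set $\Phi\subset k$ with $|\Phi|>\deg h/\varepsilon$, in which every $F\in\F$ has density at least $1-\varepsilon$ if $F\cap k$ is thick, and at most $\varepsilon$ otherwise. Call $F$ \emph{large} in the first case. In terms of $\Phi$, largeness is an $A$-definable condition on $w$ and $t$. In terms of thickness, it is invariant under affine maps with coefficients in $k$.

\textit{(2) In a suitable subfield, large means of maximal rank.}

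Consider
$$H=\{u\in K:\text{for all }F\in\F,\ F\text{ is large if and only if }F-u\text{ is large}\}.$$
This is an $A$-definable additive group containing $k$. It is stable under multiplication by $\lambda\in k^\times$, because $F-\lambda u=\lambda(\lambda^{-1}F-u)$. Hence
$$K_1=\{\lambda\in K:\lambda H\subset H\}$$
is an $A$-definable ring with $k\subset K_1\subset H$. By Fact~\ref{cyclic} and Lemma~\ref{rac}, it is a field, and it is relatively algebraically closed in $K$.

Let $F\in\F$ be $A$-definable. If $F$ is large, it has density at least $1-\varepsilon$ in $u+\Phi$ for every $u\in K_1$. If not, it has density at most $\varepsilon$ in each of these sets. So Lemma~\ref{translate} gives
\begin{equation}\label{large}
\begin{aligned}
CB_A(K_1\setminus F)&<CB_A(K_1)\quad\text{if $F$ is large},\\
CB_A(K_1\cap F)&<CB_A(K_1)\quad\text{otherwise}.
\end{aligned}
\end{equation}
In particular, $F$ is large exactly when $K_1\cap F$ has the same rank as $K_1$.

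\textit{(3) We exchange the coordinates.}

For $W\subset K^d$ and $w\in\Phi^{d-1}$, let $W[j,w]$ be the set of $u\in K$ such that inserting $u$ in $w$ at the $j$th place gives a point of $W$. For $1\leq j\leq d$, the sets $W_{j-1}[j,w]$ and $W_j[j,w]$ are $A$-definable members of $\F$. Put
$$C=\{x\in U\cap K_1^d:(g_1(x),\dots,g_{j-1}(x),x_{j+1},\dots,x_d)=w\}.$$
The maps $x\mapsto x_j$ and $x\mapsto g_j(x)$ send $C$ to $K_1\cap W_{j-1}[j,w]$ and to $K_1\cap W_j[j,w]$ respectively, with fibres of bounded finite size. Both are onto, because $K_1$ is relatively algebraically closed in $K$. By Fact~\ref{fibres} and \eqref{large}, the set $W_{j-1}[j,w]$ is large if and only if $W_j[j,w]$ is. So their densities in $\Phi$ differ by at most $\varepsilon$. Let $\delta_j$ be the density of $W_j$ in $\Phi^d$. Averaging over $w$, we get
$$|\delta_j-\delta_{j-1}|\leq\varepsilon.$$

As $W_0=U$, and as $h$ vanishes on a proportion at most $\deg h/|\Phi|$ of the grid $\Phi^d$, we have $\delta_0\geq1-\varepsilon$. On the other hand, $W_d[d,w]$ is disjoint from the image of $K_1$ under
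$$z\mapsto-(z^d+w_1z^{d-1}+\dots+w_{d-1}z).$$
By Fact~\ref{fibres}, this image has the same rank as $K_1$. So $W_d[d,w]$ is not large, by \eqref{large}, and $\delta_d\leq\varepsilon$. Altogether $1-\varepsilon\leq(d+1)\varepsilon$, against the choice of $\varepsilon$.
\end{proof}

Recall that a structure is \emph{$n$-dependent} if no formula $\psi(x_1,\dots,x_n;\theta)$ shatters products $E_1\times\dots\times E_n$ of arbitrarily large finite sets. For $n=1$, this is the absence of the independence property.

\begin{cor}
A weakly small field which is $n$-dependent for some $n$, as a pure field, is algebraically closed.
\end{cor}

\begin{proof}
Otherwise, take $\varphi$ from Theorem~\ref{shatter}, and $E_i=m^i\cdot\{0,\dots,m-1\}$. The sum is injective on $E_1\times\dots\times E_n$, so $\varphi(x_1+\dots+x_n,\theta)$ shatters this product for every $m$.
\end{proof}

\section{Finite sets and Cantor rank}\label{finite}

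A structure \emph{eliminates $\exists^\infty$} if the finite members of any definable family of its subsets have bounded size. Recovering arithmetic from a family of large finite sets is an idea going back to Julia Robinson \cite{Rob}. Here we must in addition bring the arithmetic down to one variable.

\begin{prop}\label{uf}
Let $K$ be a weakly small field in which a formula $\varphi(x,\theta)$ shatters every finite subset. Then $K$ eliminates $\exists^\infty$.
\end{prop}

\begin{proof}
Let $(Y_b)$ be a definable family of subsets of $K$. Call \emph{coded} the subsets of $Y_b$ of the form $Y_b\cap\varphi(K,\theta)$, and the relations of the form
$$\{(x,x')\in Y_b\times Y_{b'}:\varphi(x+tx',\theta)\}.$$
One can quantify over coded subsets and relations. If $Y_b$ and $Y_{b'}$ are finite, then $(x,x')\mapsto x+tx'$ is injective on $Y_b\times Y_{b'}$ for all but finitely many $t$. In that case, every subset and every relation is coded.

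\textit{(1) The finiteness of $Y_b$ is a definable condition on $b$.}

Consider the conjunction of the following first order conditions.
\begin{itemize}
\item The empty set is coded, and adding a point of $Y_b$ to a coded subset gives a coded subset.
\item Some coded relation is a linear order on $Y_b$ with a least element, in which every element other than a greatest one has a successor.
\end{itemize}
They hold if $Y_b$ is finite and non-empty. Suppose that they hold for an infinite $Y_b$. The order then begins with $y_0<y_1<\cdots$, and every finite subset is coded. For a prime $p$, let $\psi_p(x)$ say that there is a coded set $Z$ with these properties: it contains $y_0$ and $x$, it omits $y_1,\dots,y_{p-1}$, and whenever $z$ has a $p$th successor $z'\leq x$, it contains $z$ if and only if it contains $z'$. Then $\psi_p(y_m)$ holds exactly when $p$ divides $m$. The formulas $\psi_p$ are thus independent, and they share a finite set of parameters. This gives $2^{\aleph_0}$ types in one variable over that set, a contradiction.

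\textit{(2) We reduce to one variable.}

Assume from now on that the finite $Y_b$ have unbounded size. Let $\sigma$ range over the definable set of pairs $(b,\theta)$ with $Y_b$ finite, and put $Z_\sigma=Y_b\cap\varphi(K,\theta)$. Every natural number is the size of some $Z_\sigma$. The relation $|Z_\sigma|\leq|Z_{\sigma'}|$ is definable, by means of coded injections.

Say that a function $f:K^m\to\N$ is \emph{definable} if the relation $f(x)=|Z_\sigma|$ is definable. There is an unbounded one: send $b$ to $|Y_b|$ if this is finite, and to $0$ otherwise. Choose an unbounded definable $f$ with $m$ least. If $m>1$, then $f(a,\cdot)$ is bounded for each $a\in K$, and $a\mapsto\max f(a,\cdot)$ is an unbounded definable function of one variable. So $m=1$.

\textit{(3) We build $2^{\aleph_0}$ types.}

Let $f'(x)$ be the number of values of $f$ which are smaller than $f(x)$. The function $f'$ maps $K$ onto $\N$. Given $x$, choose $\sigma$ with $|Z_\sigma|=f(x)$ and a coded linear order on $Z_\sigma$. Let $Z$ be the set of elements whose number of predecessors is a value of $f$. Every set of predecessors is some $Z_{\sigma'}$, so $Z$ is definable uniformly in these choices, and it has $f'(x)$ elements. A prime $p$ divides $f'(x)$ exactly when $Z$ carries a coded equivalence relation with classes of size $p$. So the sets $\{x\in K:p\text{ divides }f'(x)\}$ are all definable over one finite set. As they are independent, $K$ is not weakly small, a contradiction.
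\end{proof}

\begin{proof}[Proof of Theorem B]
The first two points are Theorem~\ref{shatter} and Proposition~\ref{uf}. Let $Y\subset K$ be infinite and definable. By the second point, there is $m$ such that a set of the form $Y\cap\varphi(K,\theta)$ or $Y\setminus\varphi(K,\theta)$ is infinite as soon as it has $m$ elements. Shattering $2m$ points of $Y$ gives $\theta$ for which both sets have at least $m$ elements.
\end{proof}

\begin{proof}[Proof of Theorem A]
A continuous image of a scattered compact Hausdorff space is scattered. So we may pass to the language of rings, and $S_1(A)$ is scattered for every finite $A\subset K$. Being compact and metrisable, it is countable. Thus $K$ is weakly small.

The types in $S_1(K)$ which are not realised in $K$ form a non-empty closed set, which has an isolated point. A formula isolating this point in that closed set defines an infinite set, every definable subset of which is finite or cofinite. By Theorem~B, the field $K$ is algebraically closed.
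\end{proof}

\begin{cor}
Let $K$ be a countable field of characteristic zero which is not algebraically closed. Then there are $2^{\aleph_0}$ complete $1$-types over $K$ in the language of rings.
\end{cor}

\begin{proof}
The space $S_1(K)$ is compact and metrisable. By Theorem~A it is not scattered, so it contains a Cantor set.
\end{proof}

\end{document}
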